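\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hg}{\widehat{\nabla}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\OPT}{\mathsf{OPT}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{argmin}

\title{Adaptive Tracking of Quadratic Forms and\\
L\"owner--John Ellipsoids in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

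\begin{document}
\maketitle

\begin{abstract}
Let $a_1,\dots,a_n\in\R^d$, and let $f_1,\dots,f_n$ be convex nondecreasing losses, not necessarily smooth. We study the matrix version of empirical risk minimization (ERM) given by
\[
\min_{X\succ0}\ -\log\det X+\sum_{i=1}^n f_i(a_i^\top Xa_i).
\]
It captures the minimum-volume enclosing ellipsoid, the John ellipsoid of a symmetric polytope, and D-optimal design. For these problems, constant additive error means a constant factor in volume, and all earlier worst-case bounds known to us for reaching it are $\Omega(nd^2)$. For every fixed $\tau>0$ we reach additive error $\delta$ in time
$\Ot(nd^{1+\tau}/\sqrt\delta+\poly(d/\delta))$.
For tall inputs and constant $\delta$ this is almost linear in the size of the data. It is polynomially smaller than the $n\times d^2$ feature matrix of the problem.

The main ingredient is a data structure that estimates all $n$ values $a_i^\top Ha_i$ while an adaptive adversary moves the matrix $H$. Its cost is linear in the ratio of the distance moved to the accuracy, whereas the cost of sketching linear forms is quadratic in this ratio.
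\end{abstract}

\tableofcontents

\section{Introduction}

Many estimation problems fit a positive definite matrix to data $a_1,\dots,a_n\in\R^d$ by minimizing
\begin{equation}\label{eq:erm}
\cF(X)=-\log\det X+F(X),\qquad F(X)=\sum_{i=1}^n f_i(a_i^\top Xa_i).
\end{equation}
Here $X$ is an inverse covariance, and $f_i$ charges the $i$-th point for its squared Mahalanobis norm. Linear losses give the Gaussian maximum likelihood estimate. The loss $\frac2p t^{p/2}$ with $p\ge2$ gives the ellipsoid that defines the $\ell_p$ Lewis weights. Hinge losses give ellipsoids that tolerate outliers, and a steep enough hinge gives
\begin{equation}\label{eq:john}
\max_{X\succ0}\ \log\det X\quad\text{subject to}\quad a_i^\top Xa_i\le1\ \text{ for all }i.
\end{equation}
This is the L\"owner--John problem \cite{John48}. Its solution describes the smallest centered ellipsoid containing the $a_i$, and also the largest ellipsoid inside the polytope $\{x:|a_i^\top x|\le1\ \forall i\}$. Its dual is D-optimal design \cite{KW60}. The book \cite{Todd16} surveys the applications.

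\subsection{ERM and Enclosing Ellipsoids}

Tall dense linear programs can be solved in nearly linear time \cite{BLSS20,BLL21}. Liu, Peng, Tang, Weng and Yang \cite{LPTWY25} extended this to ERM over vectors, with time $\Ot(nd+d^6\sqrt n)$ for an $n\times d$ feature matrix. Later work gave a Lee--Sidford barrier for semidefinite programs \cite{SZ26} and solved general linear programs in matrix multiplication time \cite{JKZ26}. These results suggest that a tall convex problem should cost little more than reading its data.

Problem \eqref{eq:erm} tests this principle, because its data is much smaller than its feature matrix. The features are the rank-one matrices $a_ia_i^\top$. A solver that is linear in the feature matrix takes time $nd^2$, while the input consists of $nd$ numbers.

Specialized algorithms for \eqref{eq:john} stop at the same bound. Following Khachiyan \cite{Kha96}, Kumar and Y{\i}ld{\i}r{\i}m \cite{KY05} approximate the volume within $1+\delta$ in time $\Ot(nd^3/\delta)$. Cohen, Cousins, Lee and Yang \cite{CCLY19} satisfy the optimality conditions within $1+\eps$ using $\Ot(1/\eps)$ leverage score computations. Woodruff and Yasuda \cite{WY24} implement this in time $\Ot(nd/\eps)$ on very tall inputs. See \cite{LYJGH26} for further work on the dependence on $\eps$, and \cite{FLPS22,Pad26} for Lewis weights, where the number of leverage score computations grows polynomially with $p$.

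An error $\eps$ in the optimality conditions controls the volume only within $(1+\eps)^{d/2}$. To get a constant factor, or to be sure of being close to the true ellipsoid in every direction, one takes $\eps\approx1/d$. The bounds above are then at least $nd^2$.

\subsection{Our Results}

We remove the extra factor of $d$. Call $f:\R\to[0,\infty)$ a \emph{$\kappa$-regular loss}, for $\kappa\ge1$, if it is convex and $\kappa$-Lipschitz, vanishes on $(-\infty,0]$, and has $f(\kappa)\ge1$. Such a loss is nondecreasing. We assume that values and subgradients are available in constant time.

Our bounds involve a pair $(\tau,C)$ that describes the cost of multiplying a tall matrix by a square one (Definition~\ref{def:adm}). Every $\tau\in(0,1]$ is admissible with some constant $C$. If $\tau>\omega-2$, where $\omega$ is the matrix multiplication exponent, one can take $C=3$.

\begin{theorem}\label{thm:main}
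Fix an admissible pair $(\tau,C)$. Given $a_1,\dots,a_n$ spanning $\R^d$, $\kappa$-regular losses $f_i$, and $\delta\in(0,1]$, a randomized algorithm finds, with high probability, a matrix $X\succ0$ with $\cF(X)\le\min\cF+\delta$ in time
\[
\Ot\bigl((nd^{1+\tau}+d^{C+1})\,\delta^{-1/2}+d^9\delta^{-4}\bigr).
\]
If $X_*$ is the minimizer, then $\|X_*^{-1/2}XX_*^{-1/2}-I\|_F=O(\sqrt\delta)$. Here $\Ot$ hides powers of $\log(n\kappa/\delta)$.
\end{theorem}

Nothing is assumed about the conditioning or the distribution of the data. Evaluating $\cF$ at a single matrix by fast matrix multiplication takes time $O(nd^{1+\tau}+d^C)$. So for tall inputs and constant $\delta$, the whole algorithm costs as much as polylogarithmically many evaluations.

\begin{theorem}\label{thm:john}
For every fixed $\tau>0$, each of the following can be computed with high probability in time $\Ot(nd^{1+\tau}/\sqrt\delta+\poly(d/\delta))$.
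\begin{enumerate}
\item An ellipsoid inside the bounded polytope $\{x:|a_i^\top x|\le1\ \forall i\}$ whose volume is within a factor $1+\delta$ of the maximum.
\item An ellipsoid, with arbitrary center, that contains $n$ given points affinely spanning $\R^d$ and whose volume is within a factor $1+\delta$ of the minimum.
\item A probability vector $v$ for which $\det(\sum_iv_ia_ia_i^\top)$ is within a factor $1+\delta$ of the maximum.
\end{enumerate}
\end{theorem}

Both theorems rest on the following data structure.

\begin{theorem}\label{thm:track}
Fix an admissible pair $(\tau,C)$, and let nonzero vectors $a_1,\dots,a_n$ span $\R^d$. In time $\Ot(nd^{1+\tau}+d^C)$ one can compute a matrix $W\succeq I/d$ with $\tr W\le\lceil\log_2d\rceil$ and the scales
\[
\sigma_i=\bigl((a_i^\top Wa_i)\,\|a_i\|^2/d\bigr)^{1/2},
\]
such that the following holds for every $\gamma>0$. There is a data structure that receives symmetric matrices $H_1,\dots,H_Q$ from an adaptive adversary and, after each $H_q$, outputs $y\in\R^n$ with
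\[
\bigl|y_i-a_i^\top H_qa_i/\sigma_i\bigr|\le\gamma\qquad\text{for all }i.
\]
With high probability all outputs are correct and the total time is
\[
\Ot\bigl((1+L/\gamma)\,nd^{1+\tau}+Q(n+d^C)\bigr),\qquad L=\sum_{q<Q}\|H_{q+1}-H_q\|_F.
\]
\end{theorem}

For unit vectors in isotropic position, $\sigma_i=\Ot(1/d)$. The theorem then follows all $n$ forms to accuracy $1/d$ along a path of length one, at the price of polylogarithmically many evaluations. Evaluating them afresh after each move of length $1/d$ would take $d$ evaluations.

Our result falls short of \cite{LPTWY25} in one respect: the dependence on $1/\delta$ is polynomial rather than logarithmic. The leading term beats $nd^2$ when $\delta\gg d^{-2+2\tau}$. We do not know whether almost-linear time is possible at inverse-polynomial $\delta$. The speedup also depends on fast matrix multiplication, and $C$ grows as $\tau\to0$.

\section{Preliminaries}

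\subsection{General Notation}

We assume $n\ge d\ge2$ and discard zero data vectors. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\langle\cdot,\cdot\rangle$ for the trace inner product. Logarithms are natural unless a base is shown. Set
\[
P=100n\kappa/\delta.
\]
``With high probability'' means with probability $1-P^{-c}$, for any desired constant $c$. In Theorem~\ref{thm:track}, $P$ may be any given upper bound on $n+Q$, and $\Ot$ hides powers of $\log P$.

We count exact operations on real numbers. We allow elementary functions and uniform and Gaussian sampling at unit cost, and the eigendecomposition of a symmetric $d\times d$ matrix at cost $\Ot(d^3)$.

By convexity, a $\kappa$-regular loss satisfies
\begin{equation}\label{eq:growth}
f(t)\ge t/\kappa-1\qquad\text{for all }t.
\end{equation}

\subsection{Tall Matrix Products}

\begin{definition}\label{def:adm}
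A pair $(\tau,C)$ with $0<\tau\le1$ and $C\ge3$ is \emph{admissible} if, for all $N$ and $m$, matrix products of shapes $N\times m\times m$ and $m\times N\times m$ take $O(Nm^{1+\tau}+m^C)$ operations.
\end{definition}

Cutting the long dimension into blocks of size $m$ shows that $(\tau,3)$ is admissible for $\tau>\omega-2$. The recent bound $\omega\le9/4$ \cite{OAI26} would allow any $\tau>1/4$ here; we do not rely on it.

Let $\omega(1,1,k)$ be the exponent of products of shape $m\times m\times m^k$. It is unchanged when the three dimensions are permuted. Lotti and Romani \cite{LR83} proved that $\omega(1,1,k)-k\to1$ as $k\to\infty$. Given $\tau$, choose an integer $k$ with $\omega(1,1,k)<k+1+\tau$ and use blocks of size $m^k$. This shows that $(\tau,k+2)$ is admissible.

In particular, in time $O(nd^{1+\tau}+d^C)$ we can apply a linear map to all the $a_i$, evaluate a quadratic form at all of them, or form a weighted sum of the $a_ia_i^\top$. We call each of these operations a \emph{pass}.

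\subsection{Coordinate Sampling}

Call $u\in\R^d$ \emph{$\beta$-flat} if $\|u\|_\infty^2\le\beta\|u\|^2/d$. By concentration on the sphere, a uniformly random rotation makes $n$ fixed vectors $\beta$-flat with high probability, for some $\beta=O(\log P)$.

An \emph{$m$-sampler} is a random matrix $D=\frac dm\sum_{s=1}^me_{j_s}e_{j_s}^\top$, where the indices $j_s$ are independent and uniform.

\begin{lemma}\label{lem:sampler}
If $u$ is $\beta$-flat and $D$ is an $m$-sampler, then $z=Du-u$ satisfies $\E z=0$ and $\E zz^\top\preceq(\beta\|u\|^2/m)I$.
\end{lemma}
\begin{proof}
We have $\E D=I$ and $\E zz^\top=\frac1m\bigl(d\operatorname{diag}(u_1^2,\dots,u_d^2)-uu^\top\bigr)$.
\end{proof}

Rotating and then sampling is the idea behind the fast Johnson--Lindenstrauss transform \cite{AC09}. Sampled coordinates also drive the sublinear optimization algorithms of \cite{CHW12}.

\section{Overview}

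\subsection{Overview of the Optimization Method}

Change basis so that the current iterate is $I$, and suppose its optimality gap is at most $G$. Put $g=G/O(\log P)$. We show that some matrix with gap at most $G-g$ lies within Frobenius distance $\sqrt g$ and operator distance $1/3$ of $I$. So it suffices to solve polylogarithmically many such local problems, each to error $g/5$. Trust regions of this kind are used for scaling problems in \cite{CMTV17,AGLOW18}.

We solve a local problem by stochastic subgradient descent with very small steps. There are $\poly(d/g)$ steps, and each touches one data point. For the variance to be independent of $n$, points must be sampled roughly in proportion to their current losses. We first modify the losses so that approximate values of $a_i^\top Ya_i$ determine them within a factor of two. The data structure supplies these values. Carmon, Jambulapati, Jin and Sidford \cite{CJJS24} similarly sample from a softmax using maintained estimates of linear forms.

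The iterates stay close to a deterministic proximal point sequence, whose \emph{length} is $\Ot(\sqrt g)$. That length is all the data structure pays for.

\subsection{Overview of the Tracking Algorithm}

Take unit vectors in isotropic position and an increment $H$ with $\|H\|_F=\ell\le1$. We want every $a_i^\top Ha_i$ to accuracy $1/d$. If we treat this as an inner product in dimension $d^2$, a sketch needs about $(\ell d)^2$ coordinates, and costs that much per point.

We instead sample $m\approx\ell d$ rows and $m$ columns of $H$. The resulting submatrix has $m^2$ entries and gives about the same variance. Applying it to all points is a product of shape $n\times m\times m$, which costs only $m^{1+\tau}$ per point. So an increment of size $\ell$ costs an $\ell$ fraction of a pass. A path of length one has about $1/\ell$ increments at each dyadic scale $\ell$, so each scale costs about one pass. Dyadic decompositions like this are standard in slack maintenance \cite{BLSS20,LPTWY25}. The samples are drawn after $H$ is known, which makes adaptivity harmless.

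For general data the variance has a second term, proportional to $\|Ha_i\|^2/m$. We estimate $\|Ha_i\|$ and give each point its own sample size. This alone fails when most points lean toward a few common directions. Such points, however, can be given a larger tolerance, because stretching an ellipsoid along a few directions costs little volume. The matrix $W$ makes this trade. The scales $\sigma_i$ are large enough to bound the total sample size, and they are dominated by a quadratic form of small trace. All tolerances are then paid for by subtracting one matrix from the final iterate.

\section{Single-Step Analysis}\label{sec:step}

This section solves one local problem, assuming Theorem~\ref{thm:track}. Let
\[
U=5d\log P,\qquad
\cB_g=\{Y=Y^\top:\ \|Y-I\|_F\le\sqrt g,\ \|Y-I\|\le1/3\}.
\]

\begin{lemma}[Local step]\label{lem:step}
Suppose $F(I)\le U$ and $P^{-2}\le g\le d$. With high probability, the procedure $\textsc{LocalStep}(g)$ below returns $Y\succ0$ with $\cF(Y)\le\min_{\cB_g}\cF+g/5$ in time
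\[
\Ot\bigl((1+g^{-1/2})(nd^{1+\tau}+d^{C+1})+(1+g^{-4})\,d^9\bigr).
\]
\end{lemma}

\subsection{Surrogate Objective}

Let $W$ and $\sigma_i$ be as in Theorem~\ref{thm:track}. Put $w=\tr W\ge1$ and $u_i=a_i/\sqrt{\sigma_i}$. Since $W\succeq I/d$, we have $\|u_i\|^2\le d$. Hence
\begin{equation}\label{eq:trivial}
|u_i^\top Hu_i|\le d\|H\|_F\qquad\text{for all }H.
\end{equation}
Define
\[
K=\bigl\lceil\log_2\bigl(1+n\kappa^2(U+1)\bigr)\bigr\rceil,\quad
\gamma=\frac{\min(g,\sqrt g)}{20Kw},\quad
\lambda=\max(1,\sqrt g),\quad
E=\frac{K\gamma}2\Bigl(\frac W\lambda+\frac{\lambda I}d\Bigr).
\]

\begin{lemma}[Correction]\label{lem:E}
We have $a_i^\top Ea_i\ge K\gamma\sigma_i$ for all $i$, and $\|E\|\le1/20$. For $Y\in\cB_g$ we have $Y-E\succeq I/2$ and $\log\det(Y-E)\ge\log\det Y-g/10$.
\end{lemma}
\begin{proof}
The first claim is the AM--GM inequality. Next, $K\gamma w\lambda=g/20$ and $K\gamma w/\lambda\le1/20$. Therefore $\tr E\le g/20$ and $\|E\|\le\frac12K\gamma w(1/\lambda+\lambda/d)\le1/20$, using $g\le d$. Since $Y\succeq\frac23I$, we get $Y-E\succeq I/2$. By concavity,
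$\log\det Y-\log\det(Y-E)\le\tr((Y-E)^{-1}E)\le g/10$.
\end{proof}

Let $\pi_k=2^k/(2^K-1)$ for $0\le k<K$, so that the $\pi_k$ sum to one. Define
\[
h_i(t)=\frac1n+\sum_{k=0}^{K-1}\pi_kf_i\bigl(\sigma_i(t-k\gamma)\bigr),\qquad
S(Y)=\sum_{i=1}^nh_i(u_i^\top Yu_i),\qquad
\Phi(Y)=-\log\det Y+S(Y).
\]
Each $h_i$ is positive, convex and nondecreasing. We write $h_i'$ for a fixed choice of subgradient. Both $h_i$ and $h_i'$ can be evaluated in time $O(K)=O(\log P)$.

\begin{lemma}[Surrogate]\label{lem:h}
The following hold.
\begin{enumerate}
\item $S(Y)-1\le F(Y)$ for all $Y$.
\item If $\|Y-Z\|_F\le\gamma/d$, then $F(Y-E)\le S(Z)-1$.
\item $h_i(t+\gamma)\le2h_i(t)$ and $0\le h_i'(t)\le h_i(t)/\gamma$ for all $i$ and $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from monotonicity. For part 2, Lemma~\ref{lem:E} and \eqref{eq:trivial} give
\[
a_i^\top(Y-E)a_i\le\sigma_i\bigl(u_i^\top Zu_i-(K-1)\gamma\bigr),
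\]
and monotonicity applies again.

For part 3, write $\phi(t)=f_i(\sigma_it)$. Shifting the summation index gives
\[
h_i(t+\gamma)=\frac1n+\pi_0\phi(t+\gamma)+2\sum_{k=0}^{K-2}\pi_k\phi(t-k\gamma).
\]
The Lipschitz bound gives $\phi(t+\gamma)\le\phi(t-(K-1)\gamma)+\kappa K\gamma\sigma_i$. By Lemma~\ref{lem:E}, \eqref{eq:growth} and $F(I)\le U$, we have $K\gamma\sigma_i\le\|a_i\|^2\le\kappa(U+1)$. So the choice of $K$ gives
\[
\pi_0\phi(t+\gamma)\le2\pi_{K-1}\phi(t-(K-1)\gamma)+1/n.
\]
Hence $h_i(t+\gamma)\le2h_i(t)$. Finally, convexity gives $\gamma h_i'(t)\le h_i(t+\gamma)-h_i(t)\le h_i(t)$.
\end{proof}

\subsection{The Procedure}

For a sufficiently large constant $c_0$, set
\[
r=\frac\gamma{2d},\qquad M=\frac{17dU}\gamma,\qquad
N=\Bigl\lceil\frac{c_0M^2\log P}{r^2}\Bigr\rceil,\qquad\eta=\frac{10}N.
\]

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Procedure} $\textsc{LocalStep}(g)$
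\begin{enumerate}
\item Start the data structure of Theorem~\ref{thm:track} with accuracy $\gamma/2$. Send it $Y_0=I$.
\item For $k=0,\dots,N-1$:
\begin{enumerate}
\item If $Y_k$ is at Frobenius distance more than $r$ from the last matrix sent, send $Y_k$. Let $y$ be the latest output.
\item Draw an index $i=i_k$ with probability $p_i=h_i(y_i)/\sum_jh_j(y_j)$.
\item Set $\hg_k=-Y_k^{-1}+p_i^{-1}h_i'(u_i^\top Y_ku_i)\,u_iu_i^\top$.
\item Let $Y_{k+1}$ be the Frobenius projection of $Y_k-\eta\hg_k$ onto $\cB_g$.
\end{enumerate}
\item Return $Y_N-E$.
\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Stability Bounds}

For the analysis only, define the proximal point sequence
\[
Z_0=I,\qquad Z_{k+1}=\argmin_{Z\in\cB_g}\ \Phi(Z)+\frac1{2\eta}\|Z-Z_k\|_F^2.
\]
Strong convexity of the minimized function gives, for every $Y\in\cB_g$,
\begin{equation}\label{eq:prox}
\|Y-Z_{k+1}\|_F^2+\|Z_{k+1}-Z_k\|_F^2\le\|Y-Z_k\|_F^2+2\eta\bigl(\Phi(Y)-\Phi(Z_{k+1})\bigr).
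\end{equation}
Let $\Phi_*=\min_{\cB_g}\Phi$. The next lemma collects standard consequences of \eqref{eq:prox}; compare \cite{Gul91}.

\begin{lemma}[Reference path]\label{lem:prox}
For all $k\ge0$ we have $S(Z_k)\le2U$ and $\|Z_{k+1}-Z_k\|_F\le\eta M$. For $k\ge1$ we have $\Phi(Z_k)-\Phi_*\le g/(2\eta k)$. Moreover,
\[
\sum_{k<N}\|Z_{k+1}-Z_k\|_F\le(2+\log_2N)\sqrt g.
\]
\end{lemma}
\begin{proof}
Taking $Y=Z_k$ in \eqref{eq:prox} gives
\begin{equation}\label{eq:energy}
\|Z_{k+1}-Z_k\|_F^2\le\eta\bigl(\Phi(Z_k)-\Phi(Z_{k+1})\bigr).
\end{equation}
So $\Phi(Z_k)$ is nonincreasing, and $S(Z_k)\le\Phi(I)+\log\det Z_k\le U+1+d\le2U$.

On $\cB_g$ we have $\|Y^{-1}\|_F\le\frac32\sqrt d\le dU/\gamma$. By Lemma~\ref{lem:h}, $\Phi$ therefore has a subgradient at $Z_k$ of norm at most $dS(Z_k)/\gamma+dU/\gamma\le M$. The right side of \eqref{eq:energy} is then at most $\eta M\|Z_{k+1}-Z_k\|_F$, which bounds the step.

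Summing \eqref{eq:prox} over the first $k$ steps, with $Y$ a minimizer of $\Phi$ on $\cB_g$, gives $2\eta k(\Phi(Z_k)-\Phi_*)\le g$. By Cauchy--Schwarz and \eqref{eq:energy}, for $k\ge1$,
\[
\sum_{j=k}^{2k-1}\|Z_{j+1}-Z_j\|_F\le\sqrt{k\eta(\Phi(Z_k)-\Phi_*)}\le\sqrt g.
\]
Sum this over the powers of two below $N$, and add $\|Z_1-Z_0\|_F\le\sqrt g$.
\end{proof}

Call an index $k<N$ \emph{good} if $\|Y_k-Z_k\|_F\le r/4$ and the output $y$ used at step $k$ is correct. Suppose $k$ is good, and put $t_i=u_i^\top Y_ku_i$. By \eqref{eq:trivial}, $|y_i-t_i|\le\gamma/2+dr=\gamma$. Part 3 of Lemma~\ref{lem:h} gives $h_i(t_i)\le2h_i(y_i)$, $\sum_jh_j(y_j)\le2S(Y_k)$, and $S(Y_k)\le2S(Z_k)\le4U$. Hence, whichever index is drawn,
\begin{equation}\label{eq:bounded}
h_i(t_i)/p_i\le16U\qquad\text{and}\qquad\|\hg_k\|_F\le16dU/\gamma+dU/\gamma=M.
\end{equation}

\begin{lemma}[Coupling]\label{lem:couple}
With high probability, all outputs of the data structure are correct and $\|Y_k-Z_k\|_F\le r/4$ for all $k\le N$.
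\end{lemma}
\begin{proof}
Projection onto $\cB_g$ is nonexpansive. So for good $k$ and every $Z\in\cB_g$,
\begin{equation}\label{eq:sgd}
\|Y_{k+1}-Z\|_F^2\le\|Y_k-Z\|_F^2-2\eta\langle\hg_k,Y_k-Z\rangle+\eta^2M^2.
\end{equation}
Let $\nabla_k$ be the expectation of $\hg_k$ over the draw of $i_k$. It is a subgradient of $\Phi$ at $Y_k$, so
$\langle\nabla_k,Y_k-Z_{k+1}\rangle\ge\Phi(Y_k)-\Phi(Z_{k+1})$.
Add \eqref{eq:sgd} with $Z=Z_{k+1}$ to \eqref{eq:prox} with $Y=Y_k$. The function values cancel, leaving
\[
\|Y_{k+1}-Z_{k+1}\|_F^2\le\|Y_k-Z_k\|_F^2+\eta^2M^2+\xi_k,\qquad
\xi_k=2\eta\langle\nabla_k-\hg_k,Y_k-Z_{k+1}\rangle.
\]
Redefine $\xi_k$ to be zero unless all of $0,\dots,k$ are good. The $\xi_k$ are then martingale differences. Since $\eta M\le r/4$ for large $c_0$, they satisfy $|\xi_k|\le4\eta M(r/4+\eta M)\le2\eta Mr$.

By the maximal form of Azuma's inequality, with probability $1-P^{-c}$ every partial sum of $\eta^2M^2+\xi_k$ is at most
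\[
\frac{100M^2}N+20Mr\sqrt{\frac{2c\log P}N}\le\frac{r^2}{16},
\]
for $c_0$ large in terms of $c$. Theorem~\ref{thm:track} allows adaptive inputs, so its outputs are all correct with high probability. On these two events the claim follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Assume the event of Lemma~\ref{lem:couple}. Part 2 of Lemma~\ref{lem:h} gives $F(Y_N-E)\le S(Z_N)-1$. By concavity,
\[
\log\det Z_N-\log\det Y_N\le\|Y_N^{-1}\|_F\cdot r/4\le\gamma\le g/20.
\]
Lemma~\ref{lem:prox} gives $\Phi(Z_N)\le\Phi_*+g/20$. Combining these bounds with Lemma~\ref{lem:E} and part 1 of Lemma~\ref{lem:h},
\[
\cF(Y_N-E)\le\Phi(Z_N)-1+\frac g{10}+\frac g{20}\le\Phi_*-1+\frac g5\le\min_{\cB_g}\cF+\frac g5.
\]

For the running time, let $Y_k$ and $Y_{k'}$ be consecutive matrices sent to the data structure. They are more than $r$ apart, so
\[
\|Z_{k'}-Z_k\|_F\ge\|Y_{k'}-Y_k\|_F-r/2\ge\tfrac12\|Y_{k'}-Y_k\|_F.
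\]
By Lemma~\ref{lem:prox}, the sequence sent has length $L=\Ot(\sqrt g)$. Hence $L/\gamma=\Ot(1+g^{-1/2})$, and the number of matrices sent is $Q\le1+L/r=\Ot(d(1+g^{-1/2}))$. Theorem~\ref{thm:track} gives the first term of the claimed bound. This term also covers recomputing the $p_i$ and their prefix sums after each of the $Q$ outputs.

The rest of an iteration takes time $\Ot(d^3)$. For the projection, diagonalize $Y_k-\eta\hg_k-I$ and project its eigenvalues onto the intersection of a centered ball and a centered cube. That amounts to scaling and clipping, and the scale is found by sorting. There are $N=\Ot(d^6/\gamma^4)=\Ot(d^6(1+g^{-4}))$ iterations, which gives the second term.
\end{proof}

\section{Adaptive Tracker}\label{sec:track}

We now prove Theorem~\ref{thm:track}. We construct $W$, then estimate a single increment, and finally combine increments across scales.

\subsection{Choosing the Scales}

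For $V\succ0$ define
\[
\Sigma(V)=\frac1n\sum_{i=1}^n\frac{a_ia_i^\top}{a_i^\top Va_i}.
\]
This matrix is positive definite, satisfies $\tr(V\Sigma(V))=1$, and is nonincreasing in $V$ in the Loewner order. The iteration in the next proof is the matrix form of Cover's portfolio algorithm \cite{Cov84}, used by Lin, Cheng and Li for quantum state tomography \cite{LCL21}.

\begin{lemma}\label{lem:W}
In time $\Ot(nd^{1+\tau}+d^C)$ one can compute $W\succeq I/d$ with $\tr W\le\lceil\log_2d\rceil$ and $\Sigma(W)\preceq2I$.
\end{lemma}
\begin{proof}
Let $T=\lceil\log_2d\rceil$ and
\[
V_0=I/d,\qquad V_{t+1}=\exp\bigl(\log V_t+\log\Sigma(V_t)\bigr),\qquad W=\sum_{t<T}V_t.
\]
Each iteration takes two passes and a constant number of eigendecompositions. The Golden--Thompson inequality gives $\tr V_{t+1}\le\tr(V_t\Sigma(V_t))=1$. So $\tr W\le T$. Also $\log V_T\preceq0$, which means $\sum_{t<T}\log\Sigma(V_t)\preceq(\log d)I$.

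For $t<T$ we have $W\succeq V_t$, and so $\Sigma(W)\preceq\Sigma(V_t)$. The logarithm is operator monotone, so $T\log\Sigma(W)\preceq(\log d)I$. Thus $\Sigma(W)\preceq d^{1/T}I\preceq2I$.
\end{proof}

As before, put $u_i=a_i/\sqrt{\sigma_i}$. The definition of $\sigma_i$ gives $\|u_i\|^2u_iu_i^\top=d\,a_ia_i^\top/(a_i^\top Wa_i)$. Therefore
\begin{equation}\label{eq:balanced}
\|u_i\|^2\le d\qquad\text{and}\qquad\sum_{i=1}^n\|u_i\|^2u_iu_i^\top\preceq2nd\,I.
\end{equation}
We apply one random rotation to all the $u_i$, and conjugate every incoming matrix by it in time $O(d^3)$. This preserves \eqref{eq:balanced} and the values to be estimated. So we may assume that every $u_i$ is $\beta$-flat, with $1\le\beta=O(\log P)$. We use no other property of the rotation, and the adversary may know it.

\subsection{Estimating One Increment}

\begin{lemma}\label{lem:increment}
Given $\ell\in[1/d,1]$ and a symmetric $H$ with $\|H\|_F\le\ell$, one can estimate every $u_i^\top Hu_i$ within additive error $1$ in time $\Ot(\ell\,nd^{1+\tau}+d^C)$. This holds with high probability over randomness drawn after $H$ is given.
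\end{lemma}
\begin{proof}
We first compute numbers $\rho_i$ satisfying
\begin{equation}\label{eq:rho}
\max\bigl(\|Hu_i\|,\sqrt\ell\bigr)\le\rho_i\le20\|Hu_i\|+21\sqrt\ell.
\end{equation}
Let $D$ be an $m_0$-sampler with $m_0=\lceil100\beta d\ell\rceil$, and let $x$ be an independent standard Gaussian vector. The vector $DHx$ has at most $m_0$ nonzero entries. So all the numbers $|x^\top HDu_i|$ can be computed in time $O(nm_0+d^2)$.

By Lemma~\ref{lem:sampler}, $\E\|H(Du_i-u_i)\|^2\le\beta d\ell^2/m_0\le\ell/100$. So $\|HDu_i\|$ is within $\sqrt\ell$ of $\|Hu_i\|$ with probability at least $0.99$. A standard Gaussian has absolute value in $[0.1,2]$ with probability at least $0.87$. Hence, with probability at least $0.86$,
\[
0.1\bigl(\|Hu_i\|-\sqrt\ell\bigr)\le|x^\top HDu_i|\le2\bigl(\|Hu_i\|+\sqrt\ell\bigr).
\]
Repeat $O(\log P)$ times, and let $\rho_i$ be $\sqrt\ell$ plus ten times the median. Then \eqref{eq:rho} holds for all $i$ with high probability. We condition on this.

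Let $m_i\ge1$ be the least power of two that is at least $10\beta\|u_i\|^2\rho_i^2$. By \eqref{eq:balanced}, $\sum_i\|u_i\|^2\|Hu_i\|^2\le2nd\ell^2$. Together with \eqref{eq:rho} and $1/d\le\ell\le1$, this gives
\begin{equation}\label{eq:total}
\sum_im_i\le n+O(\beta)\sum_i\|u_i\|^2\bigl(\|Hu_i\|^2+\ell\bigr)=O(\beta nd\ell).
\end{equation}

Evaluate the form exactly on the points with $m_i\ge d$, using one matrix product. Group the other points by the value of $m_i$. For the group with value $m$, draw independent $m$-samplers $D$ and $D'$, and estimate $u_i^\top Hu_i$ by $u_i^\top DHD'u_i$.

Put $z=Du_i-u_i$ and $z'=D'u_i-u_i$. The error of the estimate is
\[
z^\top Hu_i+u_i^\top Hz'+z^\top Hz'.
\]
Since $z$ and $z'$ are independent and centered, the three terms are centered and uncorrelated. By Lemma~\ref{lem:sampler}, both covariance matrices are at most $I/(10\rho_i^2)$. So the variance is at most
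\[
\frac{2\|Hu_i\|^2}{10\rho_i^2}+\frac{\|H\|_F^2}{100\rho_i^4}\le0.21.
\]
By Chebyshev's inequality the error is at most $1$ with probability at least $0.79$. The median of $O(\log P)$ repetitions is then accurate for all $i$ with high probability.

The matrix $DHD'$ has at most $m$ nonzero rows and at most $m$ nonzero columns. So the estimates for a group of $n_m$ points take one product of shape $n_m\times m\times m$, followed by $n_m$ inner products of length $m$. There are $O(\log d)$ groups. The total cost, including the exactly evaluated points, is $\Ot(d^\tau\sum_im_i+d^C)$. Now apply \eqref{eq:total}.
\end{proof}

\subsection{Combining Scales}

\begin{proof}[Proof of Theorem~\ref{thm:track}]
Compute $W$ by Lemma~\ref{lem:W}, and then the $\sigma_i$ and the rotated $u_i$ in a constant number of passes. Set
\[
J=\lfloor\log_2d\rfloor,\qquad\gamma'=\frac\gamma{J+1},\qquad\ell_j=\frac{2^j\gamma'}d\quad(0\le j\le J).
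\]
We keep anchor matrices $A_0,\dots,A_J$ and vectors $y^{(0)},\dots,y^{(J)}$. With $H$ the current matrix, the invariants are:
\begin{itemize}
\item $\|H-A_j\|_F\le\ell_j$ for all $j$;
\item $y^{(J)}_i=u_i^\top A_Ju_i$;
\item $|y_i^{(j)}-u_i^\top(A_j-A_{j+1})u_i|\le\gamma'$ for $j<J$.
\end{itemize}
The output is $y=\sum_jy^{(j)}$. By telescoping and \eqref{eq:trivial}, its error is at most $J\gamma'+d\ell_0=\gamma$. Initially all anchors equal $H_1$, which costs one pass.

When a new matrix $H$ arrives, find the largest $j$ with $\|H-A_j\|_F>\ell_j$. If there is none, nothing changes. Otherwise set $A_0=\dots=A_j=H$, set $y^{(j')}=0$ for $j'<j$, and recompute $y^{(j)}$. For $j=J$ this is one pass. For $j<J$, the maximality of $j$ gives $\|A_j-A_{j+1}\|_F\le\ell_{j+1}$. We then apply Lemma~\ref{lem:increment} to $(A_j-A_{j+1})/\gamma'$ with $\ell=2^{j+1}/d\le1$, and multiply the result by $\gamma'$. In both cases the invariants are restored in time $\Ot(2^jnd^\tau+d^C)$.

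Charge this recomputation to the part of the input path since $A_j$ was last set. That part has length more than $\ell_j$, and the parts charged at a fixed level are disjoint. So level $j$ is recomputed at most $L/\ell_j=Ld/(2^j\gamma')$ times. Summed over all levels, the terms $2^jnd^\tau$ contribute $\Ot((L/\gamma)nd^{1+\tau})$. All other work takes time $\Ot(n+d^C)$ per input.

Each call to Lemma~\ref{lem:increment} uses fresh randomness. It therefore succeeds with high probability conditioned on the entire past. A union bound over at most $Q$ calls completes the proof.
\end{proof}

\section{Implementation and Runtime Analysis}

\subsection{Initial Point}

For an invertible $B$, the substitution $a_i\mapsto Ba_i$, $X\mapsto B^{-\top}XB^{-1}$ preserves $F$ and shifts $\cF$ by a constant. So after two passes we may assume $\sum_ia_ia_i^\top=I$. Write $\gap(X)=\cF(X)-\min\cF$.

\begin{lemma}\label{lem:opt}
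The function $\cF$ has a unique minimizer $X_*$. It satisfies $F(X_*)\le d$ and $X_*\preceq2\kappa nI$, and we have $\gap(I/\kappa)\le2d\log P$. If $X\succ0$ and $\mu_1,\dots,\mu_d$ are the eigenvalues of $X_*^{-1}X$, then
\begin{equation}\label{eq:gap}
\gap(X)\ge\sum_{j=1}^d(\mu_j-1-\log\mu_j).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:growth}, $F(X)\ge\tr(X)/\kappa-n$. So $\cF$ has compact sublevel sets, and it is strictly convex. At the minimizer, $X_*^{-1}$ is a subgradient of $F$. That is,
\[
F(X)\ge F(X_*)+\tr(X_*^{-1}X)-d\qquad\text{for all symmetric }X.
\]
This gives \eqref{eq:gap}. Taking $X=0$ gives $F(X_*)\le d$, and hence $\tr X_*\le\kappa(n+d)\le2\kappa n$.

Finally, $F(I/\kappa)\le\sum_i\|a_i\|^2=d$ and $\cF(X_*)\ge-d\log(2\kappa n)$. So $\gap(I/\kappa)\le d+d\log(2\kappa^2n)\le2d\log P$.
\end{proof}

\subsection{Progress Within the Trust Region}

Let $\theta=1/(12\log P)$.

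\begin{lemma}\label{lem:progress}
Suppose $X\succeq P^{-2}I$ and $\gap(X)\le G\le2d\log P$. Then $F(X)\le U$. After the substitution $a_i\mapsto X^{1/2}a_i$, which sends $X$ to $I$, the region $\cB_{\theta G}$ contains a matrix with gap at most $(1-\theta)G$.
\end{lemma}
\begin{proof}
Let $\mu_j$ be as in Lemma~\ref{lem:opt}. We have $\mu_j\ge P^{-2}/(2\kappa n)\ge P^{-3}$. Since $\log\mu\le\mu/2$, \eqref{eq:gap} gives $\mu_j\le2(G+1)\le P^2$. Hence
\[
F(X)=\gap(X)+F(X_*)+\sum_j\log\mu_j\le2d\log P+d+2d\log P\le U.
\]

In the new coordinates the minimizer is a matrix $Y_*$ with eigenvalues $e^{x_j}$, where $x_j=-\log\mu_j$ and $|x_j|\le3\log P$. We use the inequality $e^{-x}-1+x\ge x^2/(2+|x|)$. For $x\le0$ it follows from Taylor's theorem, and for $x\ge0$ it is equivalent to $\tanh(x/2)\le x/2$. With \eqref{eq:gap} it gives $\sum_jx_j^2\le4G\log P$.

Let $Y=Y_*^\theta$. Since $|\theta x_j|\le1/4$, we have $|e^{\theta x_j}-1|\le1.2\,\theta|x_j|\le1/3$. Also $\|Y-I\|_F^2\le1.44\,\theta^2\cdot4G\log P\le\theta G$. So $Y\in\cB_{\theta G}$.

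By AM--GM on the eigenvalues, $Y\preceq(1-\theta)I+\theta Y_*$. The function $F$ is convex and monotone in the Loewner order, so $F(Y)\le(1-\theta)F(I)+\theta F(Y_*)$. Since $\log\det Y=\theta\log\det Y_*$, the same inequality holds for $\cF$. This bounds the gap of $Y$.
\end{proof}

\subsection{Overall Runtime Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $X=I/\kappa$ and $G=2d\log P$. We maintain $X\succeq P^{-2}I$ and $\gap(X)\le G$. While $G>\delta$, do the following.
\begin{enumerate}
\item Run $\textsc{LocalStep}(\theta G)$ on the vectors $X^{1/2}a_i$, and let $Y$ be its output.
\item Replace $X$ by $X^{1/2}YX^{1/2}+P^{-2}I$, and $G$ by $(1-\theta/2)G$.
\end{enumerate}
We have $P^{-2}\le\theta\delta\le\theta G\le d$. So Lemmas~\ref{lem:progress} and~\ref{lem:step} apply, and give
\[
\gap(X^{1/2}YX^{1/2})\le(1-\theta)G+\theta G/5.
\]
Adding $P^{-2}I$ does not decrease the determinant, and it increases $F$ by at most $\kappa d/P^2\le\theta\delta/5$. The new gap is therefore at most $(1-3\theta/5)G$, and the invariant is preserved.

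There are $O(\log^2P)$ rounds. Each costs one pass and one call to Lemma~\ref{lem:step} with $g\ge\theta\delta$. This gives the stated time.

At the end, $\gap(X)\le\delta\le1$. By \eqref{eq:gap}, all $\mu_j$ then lie in a fixed compact subinterval of $(0,\infty)$. On that interval $(\mu-1)^2=O(\mu-1-\log\mu)$, so $\sum_j(\mu_j-1)^2=O(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:john}]
Take $f_i(t)=d\max(t-1,0)$, which is $d$-regular. For $X\succ0$, let $s=\max(1,\max_ia_i^\top Xa_i)$. Then $X/s$ is feasible for \eqref{eq:john}, and
\[
-\log\det(X/s)\le-\log\det X+d(s-1)\le\cF(X).
\]
On feasible matrices $\cF=-\log\det$. So $\OPT:=\min\cF$ is the negative of the value of \eqref{eq:john}. Theorem~\ref{thm:main} and one further pass give a feasible $X$ whose determinant is within a factor $e^\delta$ of optimal.

For part 1, the image of the unit ball under $X^{1/2}$ lies in the polytope exactly when $X$ is feasible. Its volume is proportional to $\sqrt{\det X}$, and $e^{\delta/2}\le1+\delta$. By symmetry, some largest inscribed ellipsoid is centered at the origin.

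For part 2 we use the standard lifting \cite{Todd16}. Given points $q_i\in\R^d$, solve \eqref{eq:john} in dimension $d+1$ with $a_i=(q_i,1)$. Any $X\succ0$ can be written as
\[
(q,1)^\top X(q,1)=(q-c)^\top V(q-c)+b,\qquad\det X=b\det V,
\]
with $V\succ0$ and $b>0$. If $X$ is feasible, then $b<1$ and the ellipsoid $\{q:(q-c)^\top V(q-c)\le1-b\}$ contains all the points. Its squared volume, relative to the unit ball, is $b(1-b)^d/\det X$. This is at most $c_d/\det X$, where $c_d=\max_{0<b<1}b(1-b)^d$. Conversely, every enclosing ellipsoid arises from a feasible $X$ whose $b$ attains this maximum. So the computed ellipsoid has volume within a factor $e^{\delta/2}$ of the minimum.

Part 3 is proved in Appendix~\ref{sec:design}.
\end{proof}

\appendix

\section{Recovering a D-Optimal Design}\label{sec:design}

We prove part 3 of Theorem~\ref{thm:john} by showing that the points sampled in one further local step form a core set. Keep the hinge losses and the notation $\OPT$ from the proof of parts 1 and 2.

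Let $g=\delta/9$. Compute a feasible $X$ with gap at most $g/20$, and change basis so that $X=I$. Then $F(I)=0$ and $\OPT\ge-g/20$. Since $\sqrt g\le1/3$, the region $\cB_g$ is a Frobenius ball. Run $\textsc{LocalStep}(g)$ and let $\cC=\{i_0,\dots,i_{N-1}\}$. This set has size $\Ot(d^6/\delta^4)$.

\begin{lemma}\label{lem:core}
With high probability, every $Y\succ0$ with $a_i^\top Ya_i\le1$ for all $i\in\cC$ satisfies $-\log\det Y\ge\OPT-0.17g$.
\end{lemma}
\begin{proof}
Assume the event of Lemma~\ref{lem:couple}. Let $Y$ maximize $\log\det$ among the matrices in $\cB_g$ that satisfy the constraints in $\cC$. Summing \eqref{eq:sgd} with $Z=Y$ gives
\[
\frac1N\sum_{k<N}\langle\hg_k,Y_k-Y\rangle\le\frac g{20}+\frac{5M^2}N\le\frac g{20}+\gamma^2\le0.06g.
\]
For $i\in\cC$ we have $h_i(u_i^\top Yu_i)=1/n$. So by convexity,
\[
\langle\hg_k,Y_k-Y\rangle\ge\log\det Y-\log\det Y_k+\zeta_k,\qquad
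\zeta_k=\frac{h_{i_k}(u_{i_k}^\top Y_ku_{i_k})-1/n}{p_{i_k}}.
\]
The variable $\zeta_k$ does not involve $Y$. Its conditional mean is $S(Y_k)-1$, and by \eqref{eq:bounded} it lies in $[0,16U]$ when $k$ is good. Apply Azuma's inequality, stopped at the first index that is not good. For large $c_0$, with high probability, the average of the $\zeta_k$ is at least the average of $S(Y_k)-1$ minus $16Ur/M\le\gamma^2\le0.01g$.

Lemmas~\ref{lem:E} and~\ref{lem:h} give $\Phi(Y_k)-1\ge\cF(Y_k-E)-g/10\ge\OPT-g/10$. Combining these bounds,
\[
-\log\det Y\ge\OPT-0.17g\ge-0.22g.
\]

It remains to remove the restriction to $\cB_g$. The function $\psi(t)=\log\det(I+t(Y-I))$ on $[0,1]$ has $\psi(0)=0$ and $\psi''\le-\frac9{16}\|Y-I\|_F^2$. Also $\psi'(1)\ge0$, because $I$ is feasible and $Y$ is optimal. So
\[
\tfrac9{32}\|Y-I\|_F^2\le\log\det Y\le0.22g,
\]
which gives $\|Y-I\|_F^2<g$. Thus $Y$ is interior to $\cB_g$. By concavity it maximizes $\log\det$ subject to the constraints in $\cC$ alone.
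\end{proof}

In particular, the points in $\cC$ span $\R^d$. By the Kiefer--Wolfowitz duality \cite{KW60,Todd16}, for any spanning set of points the maximum of $\log\det(\sum_iv_ia_ia_i^\top)$ over probability vectors $v$ equals the minimum of $-\log\det X$ over feasible $X$, minus $d\log d$. So Lemma~\ref{lem:core} shows that restricting designs to $\cC$ loses at most $0.17g$ in the log-determinant.

Khachiyan's algorithm \cite{Kha96} finds a design on $\cC$ that is within $\delta/2$ of the best one, in time $\poly(|\cC|,d,1/\delta)$. The total loss is at most $0.52\,\delta\le\log(1+\delta)$. This proves part 3. \qed

\end{document}
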